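\documentclass[11pt]{amsart}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P^k}
\newcommand{\id}{\mathrm{id}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\e}{\mathbf e}
\newcommand{\Eu}{\mathscr E}
\newcommand{\Net}{\mathscr N}
\newcommand{\U}{\mathscr U}
\newcommand{\Hd}{\mathscr H_d(\P)}
\newcommand{\vin}{\mathsf{in}}
\newcommand{\vout}{\mathsf{out}}
\newcommand{\fetch}{\mathsf{fetch}}

\title[Stable endomorphisms which are not hyperbolic]{Stable endomorphisms of $\P$ which are neither hyperbolic nor structurally stable}
\author{Claude}
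\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $k\ge 2$, we construct a non-empty open subset of the space of all endomorphisms of $\P$ of some degree, which is stable but contains no hyperbolic map. Over no open part of it do the Julia sets move holomorphically.
\end{abstract}

\maketitle

\section{Introduction and results}

The holomorphic endomorphisms of $\P$ of algebraic degree $d\ge2$ form a complex manifold $\Hd$. Each $f\in\Hd$ has an equilibrium measure $\mu_f$, whose support $J_f$ is the (small) Julia set. We write $L(f)$ for the sum of the Lyapunov exponents of $\mu_f$. This paper compares the following three properties.

\begin{definition}
An open subset of $\Hd$ is \emph{stable} if $L$ is pluriharmonic on it. A map $f$ is \emph{hyperbolic} if it is uniformly expanding on $J_f$. It is \emph{structurally stable} if, for $g$ close to $f$, there are homeomorphisms $h_g:J_f\to J_g$ which conjugate $f$ to $g$ and tend uniformly to the identity as $g\to f$.
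\end{definition}

Hyperbolic maps are structurally stable, and their Julia sets move holomorphically \cite{Jon}. When $k=1$, stability implies structural stability by the $\lambda$-lemma \cite{MSS,Lyu,DeM}, and the assertion that it implies hyperbolicity is equivalent to the density of hyperbolic rational maps.

When $k\ge2$, Berteloot, Bianchi and Dupont \cite{BBD} proved that stability is locally equivalent to the holomorphic motion of the repelling cycles of $J_f$, and to that of a subset of $J_f$ of full measure. Berteloot and Buff \cite{BeBu}, and then Bianchi, Ji and Xie \cite{BJX}, extended these equivalences to arbitrary families. Bianchi and Rakhimov \cite{BR} obtained motions for other measures, and Astorg and Bianchi \cite{AB} showed that hyperbolicity propagates in stable families of polynomial skew products. Stability is not dense \cite{BT,Duj}. These works leave two basic questions unanswered. Does the measurable motion extend to the whole Julia set? Does a stable open subset of $\Hd$ consist of hyperbolic maps? In a special family one can prevent hyperbolicity by imposing a neutral cycle or a critical relation, but this cannot be done on an open subset of $\Hd$.

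We answer both questions negatively in every dimension $k\ge2$. The inverse branches of our maps will be modelled on the following objects. We write $z=(z_1,\dots,z_k)$, $x=z_1$, $y=z_2$, and $B(R)$ for the polydisc of radius $R$ centred at $0$.

\begin{definition}
A \emph{network} is a finite directed graph with the following data. Each vertex carries finitely many open polydiscs of $\C^k$, its \emph{domains}. Each edge $e$ carries a domain $U_e$ of its origin and a projective transformation $g_e$ without poles on $\overline{U_e}$. At each vertex, some linear form sends the closures of the domains into pairwise disjoint closed discs, and some linear form does the same for the images $g_e(\overline{U_e})$ of the incoming edges.

An \emph{$\varepsilon$-perturbation} replaces each $g_e$ by a holomorphic map $\tilde g_e$ with $|\tilde g_e-g_e|\le\varepsilon$ on $U_e$. A \emph{trajectory} is a path $e_1,\dots,e_n$ together with points $z^0,\dots,z^n$ such that $z^{i-1}\in U_{e_i}$ and $z^i=\tilde g_{e_i}(z^{i-1})$. It is \emph{safe} if $z^n$ belongs to a domain of the last vertex.
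\end{definition}

Several edges may have the same domain, so trajectories can branch. In Section \ref{SecProp} we prove the following statement.

\begin{proposition}\label{PropMain}
Let $k\ge2$. There exist $\varepsilon>0$, a network with a vertex $\vin$ at which no edge ends, and paths $\beta_n$ starting at $\vin$, of lengths tending to infinity, such that for every $\varepsilon$-perturbation:
\begin{itemize}
\item[1)] all the trajectories starting at $\vin$ from a point of $B(3)$ are safe;
\item[2)] the composition along $\beta_n$ is defined on $B(3)$, and its first coordinate is within $1/100$ of $x$;
\item[3)] the paths $\beta_n$ end at the same vertex, and every limit of these compositions has the form $\kappa\circ\varphi$, where $\varphi:B(3)\to\C$ is holomorphic and $|\varphi-x|\le 1/100$.
\end{itemize}
\end{proposition}

In Section \ref{SecThm} we realize networks by inverse branches of endomorphisms and deduce our main result.

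\begin{theorem}\label{ThmMain}
Let $k\ge2$. For infinitely many degrees $d$, there exists a non-empty stable open set $\U\subset\Hd$ in which no map is hyperbolic and no map is structurally stable.
\end{theorem}

In particular, over no open subset of $\U$ is there a continuous holomorphic motion of the Julia sets which conjugates the dynamics, although all their repelling cycles move holomorphically. The degrees are very large and we do not estimate them.

The network of Proposition \ref{PropMain} simulates itself at a smaller scale, in such a way that any perturbation cancels to first order. Every perturbation is therefore infinitely renormalizable. Self-simulation as a source of robustness comes from G\'acs \cite{Gac} and Durand, Romashchenko and Shen \cite{DRS}, and computation by piecewise affine maps from Moore \cite{Moo}. The cancellation of errors by averaging over a finite group is borrowed from quantum computation \cite{SCHL,BG}. Section \ref{SecThm} uses shears as in \cite{AL,FR}, approximation of automorphisms by endomorphisms as in \cite{Buz}, and a blender \cite{BD,Duj}. None of these results is needed in the proofs.

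\section{Words, errors, and their cancellation}\label{SecWords}

We fix a large integer $q$, a primitive root of unity $\zeta$ of order $2q(q+1)$, and an integer $P\ge2$ depending on $q$, to be specified below. The complex parameters $s,t$ satisfy
\begin{equation}\label{st}
|t|^{1/2}\le|s|\le|t|^{3/4}
\end{equation}
and $|t|$ is large. A quantity is \emph{small} if it is $O(|t|^{C-q})$, and \emph{negligible} if it is $O(|t|^{C-2q})$.

Here and below, $C$ denotes exponents which depend only on $k$. \emph{It is essential that they do not depend on $q$}: they are increased a number of times which is independent of $q$, and $q$ is finally chosen much larger than all of them. The constants in $O(\cdot)$ and the lower bound for $|t|$ may depend on $q$, on the radii $R$ and on all combinatorial choices, but not on the parameters or on the perturbations. Conditions on $B(R)$ or $B(R|t|)$ are required for every fixed $R$, and ``bounded'' means $O(1)$. We denote by $(\e_i)$ the canonical basis and by $\Eu(z)=z$ the Euler vector field.

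\medskip
The \emph{constant letters} are the following maps, each of which changes one coordinate, and their inverses:
$$E_{ab}:z_a\mapsto z_a+z_b\ \ (a\ne b),\qquad \Delta_\alpha:y\mapsto\alpha y\ \ (\alpha=\zeta,2,P),\qquad T:y\mapsto y+1 .$$
The other \emph{letters} are the following maps and their inverses:
$$D_s:y\mapsto y/s,\qquad D_t:y\mapsto y/t,\qquad M:z\mapsto \frac{z}{1+\nu y},\quad \nu=t^{-66}.$$
This section applies equally to $\nu=t^{-73}$, which will be needed once. A \emph{word} $W=a_n\cdots a_1$ has \emph{prefixes} $\phi_i=a_i\circ\dots\circ a_1$ and \emph{value} $\phi_n$, also written $W$. It is \emph{null} if its value is the identity for all $s,t$. We set $\overline W=a_1^{-1}\cdots a_n^{-1}$.

Suppose that $\|(D\phi_i)^{\pm1}\|=O(|t|^C)$ on some open set, and replace $a_i$ by $a_i\circ(\id+v_i)$, where the \emph{error} $v_i$ is holomorphic and small on the image of this set by $\phi_{i-1}$. The resulting map is $\widetilde W=W\circ\psi_n\circ\dots\circ\psi_1$, with $\psi_i=\phi_{i-1}^{-1}\circ(\id+v_i)\circ\phi_{i-1}$. At distance $|t|^{-C}$ from the boundary, Cauchy's estimates give
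\begin{equation}\label{first}
\widetilde W=W\circ(\id+\err(W))+\text{negligible},\qquad \err(W):=\sum_i\phi_{i-1}^*v_i .
\end{equation}
The length $n$ affects the constants but not the exponents. This formula will also be used for compositions of other maps. Note that $\err(W'W)=\err(W)+W^*\err(W')$.

A word is \emph{moderate} if its prefixes satisfy $|\phi_i(z)|=O(1+|z|)$ and $\|(D\phi_i)^{\pm1}\|=O(|t|^C)$ on $B(R|t|)$. This holds for words made of constant letters, of $M^{\pm1}$, and of at most $C$ letters $D_s,D_t$. Any number of moderate null words can be concatenated without increasing the exponent. If $\gamma$ and $W$ are moderate and $W$ is null, then $\overline\gamma W\gamma$ is moderate.

We now give each letter $a$ an error $v_a$, which is holomorphic and small where both $z$ and $a(z)$ lie in $B(R|t|)$. The errors of $a$ and $a^{-1}$ are unrelated. A \emph{small field} is a holomorphic vector field, depending on the parameters and on the errors, which is small on $B(R|t|)$. We write $u\equiv u'$ if $u-u'$ is negligible on $B(R)$. Pull-backs by moderate words preserve these notions. By Cauchy's estimates, a small field is equivalent to its $q$-jet at $0$. We may therefore compute in the space $\mathscr V$ of polynomial fields of degree at most $q$.

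Let $N$ be the set of small fields which are equivalent to $\err(W)$ for some moderate null word $W$, \emph{the word being independent of the parameters and of the errors}. Let $G$ be the linear group generated by the $E_{ab}$, $\Delta_\zeta$ and $\Delta_2$. It contains the finite group $H$ of monomial matrices whose non-zero entries are powers of $\zeta$. In this section we shall divide by finitely many integers which depend only on $k$ and $q$. We take for $P$ a common multiple of them.

\begin{lemma}\label{LemN}
\begin{itemize}
\item[1)] $N$ is an additive group, stable under pull-back by moderate words. Modulo $N$, the error of a moderate word depends only on its value.
\item[2)] $N$ is stable under division by $P$ and under taking homogeneous components.
\item[3)] If $(g^*-1)u\in N$ for all $g$ in a given finite set $S\subset G$, then $u$ is congruent modulo $N$ to an $S$-invariant small field in $\mathscr V$.
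\item[4)] If a constant field $c$ is in $N$, so are $z_ic$, $c_i\Eu$ and $c_iy\Eu$ for every $i$. In particular, a linear field is in $N$ as soon as its values at $\e_1,\dots,\e_k$ are.
\end{itemize}
\end{lemma}

\begin{proof}
1) Concatenation shows that $N+N\subset N$. For $W$ null we have $\err(\overline\gamma W\gamma)=\gamma^*\err(W)+\err(\overline\gamma\gamma)$. Set $\Sigma=\sum_{h\in H}h^*$, so that $\Sigma u\equiv\frac{|H|}k\operatorname{tr}(Du(0))\,\Eu$. The map $\mu(z)=\nu M(z)$ is the value of a moderate word and, for $c$ constant,
\begin{equation}\label{mu}
\mu^*\Eu=(1+\nu y)\Eu,\qquad \mu^*c=(1+\nu y)(c/\nu+c_2\Eu).
\end{equation}
Hence $\Sigma\mu^*\Eu=|H|\Eu$ and $\Sigma\mu^*c=\frac{k+1}k|H|c_2\Eu$. Since $(T^{-k})^*\Eu=\Eu-k\e_2$, the operator
$$\Sigma\mu^*(T^{-k})^*\Sigma+k|H|\Sigma$$
sends every small field to a field equivalent to $0$. Write it as $1+A$, with $A=\sum\gamma_i^*$ for a list of moderate words $\gamma_i$, and set $r=\sum\err(\overline{\gamma_i}\gamma_i)\in N$. The map $u\mapsto Au+r$ preserves $N$, so that $-u\equiv A(u+r)+r\in N$ for $u\in N$. Thus $N$ is a group, and its stability follows. If $W$ and $W'$ have the same value, then $\err(W)-\err(W')=\err(\overline{W'}W)-\err(\overline{W'}W')\in N$.

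2) and 3) For the Fischer inner product on $\mathscr V$, the adjoint of $g^*$ is the pull-back by the adjoint matrix $g^\dagger$, and $G$ is stable under $\dagger$. The operator $K_S=\sum_{g\in S}((g^\dagger)^*-1)(g^*-1)$ is self-adjoint, has algebraic eigenvalues, and its kernel consists of the $S$-invariant fields. The orthogonal projection $\Pi_S$ onto this kernel therefore satisfies $1-\Pi_S=r_S(K_S)K_S$ for some rational polynomial $r_S$. Likewise, the projections onto homogeneous components are rational polynomials in the pull-back by $2\,\id$. So it only remains to justify division by $P$.

Let $U$ be $E_{ab}$ or $T$, and $\lambda\in\Z[1/P]$. Using conjugation by diagonal matrices, we see that $U^\lambda$ is a word in constant letters. On $\mathscr V$ the operator $U^*$ is unipotent and $\lambda\log U^*=\log (U^\lambda)^*$. Moreover $U^*-1$ is the product of $\log U^*$ by a rational polynomial in $U^*$. The denominators in these formulas do not depend on $\lambda$, and we clear them by replacing $\lambda$ with $\lambda/P^2$. Thus $\lambda(U^*-1)$ is an integer combination of pull-backs, and preserves $N$. For $S=\{E_{ab}\}$, the invariant fields are the multiples of $\Eu$ and
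$$1=r_S(K_S)K_S+\frac{k}{(k+1)|H|^2}\,\Sigma\mu^*(T^*-1)\Sigma\qquad\text{on }\mathscr V.$$
Every term contains a factor $U^*-1$. Hence multiplication by $\lambda$ preserves $N$.

4) By \eqref{mu}, $c_2\Eu$ is a rational multiple of $\Sigma\mu^*c$, the linear part of $\mu^*c$ is $yc+c_2\Eu$, and the quadratic part of $\mu^*(\nu\,\id)^*c$ is $c_2y\Eu$. We conclude by permuting the coordinates.
\end{proof}

The next lemma says that any perturbation of the letters can be corrected, up to a change of coordinates and of parameters.

\begin{lemma}\label{LemGlobal}
For each letter $a$ there is a word $W_a$ of value $a$ with the following property. For any errors, there are a polynomial map $\chi$ and numbers $\tilde s,\tilde t$, with $\chi-\id$, $\tilde s/s-1$ and $\tilde t/t-1$ small, such that $\chi^{-1}\circ\widetilde W_a\circ\chi$ differs negligibly from the letter $a$ with parameters $(\tilde s,\tilde t)$, wherever $z$ and $a(z)$ are bounded. The word $W_a$ is moderate, except for $a=D_s^{-1},D_t^{-1}$, when it consists of $a$ followed by a moderate null word.
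\end{lemma}

\begin{proof}
Let $c(\gamma)$ be the class modulo $N$ of the error of a moderate word of value $\gamma$. Then $c(\gamma'\gamma)=c(\gamma)+\gamma^*c(\gamma')$. We shall make this cocycle vanish by subtracting coboundaries $u-\gamma^*u$ and the cocycle $(D\gamma)^{-1}(\alpha_s s\partial_s+\alpha_t t\partial_t)\gamma$, with $u\in\mathscr V$ and $\alpha_s,\alpha_t\in\C$ small. We write $2$ for $2\,\id$, and $T_i$ for the translation by $\e_i$.

\emph{The group $H$.} Subtracting the coboundary of $|H|^{-1}\sum_{h\in H}c(h)$, we obtain $c=0$ on $H$. Then $c(\gamma)$ is invariant under every element of $H$ which commutes with $\gamma$. Consequently $c(\gamma)$ is linear if $\gamma$ is linear, diagonal if $\gamma$ is diagonal, and $c(2)=b\Eu$ for some $b$.

\emph{Translations.} The relation $2T=T^22$ gives $Yc(T)=b\e_2$, where $Y=2^*(1+T^*)-1$. The operator $Y$ kills constants, does not raise degrees, and is triangular with diagonal entry $2^j-1$ in degree $j$. Modulo constants, its inverse is a rational polynomial in $Y$. Hence $c(T)$ is constant. As $T$ commutes with the diagonal elements of $H$ fixing $\e_2$, we have $c(T)=b'\e_2$. Subtracting the coboundary of $-b'\Eu$, which vanishes on linear maps, we obtain $c(T)=0$, and then $c(T_i)=0$ for all $i$.

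\emph{Linear letters.} Let $g$ be $E_{ab}$, $\Delta_2$ or $\Delta_P$. Since $gT_ig^{-1}$ is an integer translation, $(T_i^*-1)c(g)=0$. So $c(g)=0$ by Lemma \ref{LemN}.4. The letters $D_s,D_t$ commute with $T_i$ for $i\ne2$, and the same argument shows that $c(D_s)$ and $c(D_t)$ are multiples of $y\e_2$. We cancel them by the choice of $\alpha_s,\alpha_t$.

\emph{The letter $M$.} It commutes with $E_{ab}$ and with $z_a\mapsto2z_a$, for $a\neq2$. These maps generate a Zariski dense subgroup of the group of linear maps preserving $y$, whose invariant fields are $Q(y)\Eu$. Thus $c(M)=(b_0+b_1y+\cdots)\Eu$. With $D:y\mapsto\nu y$, the relation $DMT_1=E_{12}^{-1}DT_1M$ gives $(T_1^*-1)c(M)=0$. Therefore $b_0\e_1$ and $b_1y\e_1$ are in $N$, and so is $b_1\e_1=(T^*-1)b_1y\e_1$. By Lemma \ref{LemN}.4, $c(M)$ is represented by a field vanishing to order $3$ at $0$. Finally $M2=2M^2$ gives $(2^*-1-M^*)c(M)=0$. On $q$-jets vanishing to order $3$, this operator is triangular with diagonal entries $2^{j-1}-2\ne0$, so its inverse is a rational polynomial in it. Hence $c(M)=0$.

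The modified cocycle now vanishes on all letters except $D_s^{-1},D_t^{-1}$. Preceding each of them by a suitable null word, we obtain the words $W_a$, with $\chi=\id-u$, $\tilde s=s(1+\alpha_s)$ and $\tilde t=t(1+\alpha_t)$. For $D=D_s$ or $D_t$, we take $W_{D^{-1}}=WD^{-1}$, where $W$ is null and $\err(W)\equiv-\err(D^{-1}W_D)$.
\end{proof}

We also need to work near a \emph{site}, that is, a point $\xi\e_1$ with $\xi=O(|t|^6)$, in the \emph{local coordinate} $z-\xi\e_1$. Let $Z_\xi$ be the map which reads $E_{21}$ in this coordinate. Every letter, acting in the local coordinate, is the value of a \emph{local word} made of $Z_\xi$ and of ordinary letters, and this word does not depend on $\xi$.

Indeed, the letters other than $E_{a1}^{\pm1}$ and $M^{\pm1}$ commute with translations in $x$, and together with $E_{21}$ they give all the constant letters. In the local coordinate, the ordinary letter $M$ reads $M\circ S$, where $S:x\mapsto x-\nu\xi y$ commutes with $M$. Its conjugate by the local reflection $x\mapsto-x$ reads $M\circ S^{-1}$. The product of the two is $M^2$, which is conjugate to $M$ by a homothety of ratio $2$.

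\begin{lemma}\label{LemLocal}
Let $\theta$ be the translation from a site $\xi\e_1$ to a site $\xi'\e_1$. Assume that the ordinary letters are exact, and that $Z_\xi$, $Z_{\xi'}$, $\theta$, $\theta^{-1}$ have small errors on $B(R|t|)$ in local coordinates. There are words in these maps, independent of the sites and of the errors, with values $Z_\xi$ and $\theta$, whose perturbations differ negligibly, at bounded distance from the site, from $Z_{\xi+\delta}$ and from the translation from $(\xi+\delta)\e_1$ to $(\xi'+\delta')\e_1$. Here $\delta$ is small and determined by $\xi$ and the error of $Z_\xi$, and $\delta'$ is determined in the same way at $\xi'$.

If $b$ is an additional letter at $\xi\e_1$, with value $\id$ and a small error, there is a null word in $b$, $Z_\xi$ and the ordinary letters which begins with $b$ and has a negligible error. There is also one which ends with $b$. All these words are moderate in local coordinates.
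\end{lemma}

\begin{proof}
We regard the local words as letters, and allow $\theta^{\pm1}$ or $b$ between them in null words. The proof of Lemma \ref{LemN} is unchanged. Since $-\err(b)\in N$, the assertion on $b$ follows.

Now use only the local words at $\xi\e_1$. The proof of Lemma \ref{LemGlobal} gives $u$ such that $c(\gamma)=u-\gamma^*u$ for constant letters. The letters $E_{ab}$ with $b\ne1$, $\Delta_2$ and $T$ are exact, so $u$ is invariant under them modulo $N$. The linear ones generate a Zariski dense subgroup of the stabilizer of $\e_1$, whose invariant fields are spanned by $\e_1$ and $\Eu$. So we may take $u=-\delta\e_1+b'\Eu$. Invariance under $T$ gives $b'\e_2\in N$, hence $b'\Eu\in N$, and we may take $u=-\delta\e_1$. This settles the case of $Z_\xi$.

In local coordinates $\theta$ is the identity. Writing that it commutes with $H$ and $T$, we find that $c(\theta)+(\delta-\delta')\e_1$ is invariant under $H$ and $T$. As above, it is zero.
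\end{proof}

A word is \emph{balanced} if its positions are partitioned into \emph{groups} of $q$ or $q+1$ positions which carry the same letter and the same prefix. We may assume that the words of Lemmas \ref{LemGlobal} and \ref{LemLocal} are balanced. Indeed, we can replace $W$ by $(WW')^qW$, where $W'$ is the corrected word for the inverse map (for $Z_\xi$, conjugate $W$ by $y\mapsto -y$). A null word $W$ can be replaced by $W^q$ or by $W^{q+1}$.

\begin{lemma}\label{LemPoly}
In the setting of \eqref{first}, suppose that the errors at the positions of a group are $v(p,\cdot)$, where $v$ is holomorphic and small for $|p|\le|t|$, and where $p$ runs through the vertices of a bounded regular polygon centred at $0$. Replacing these errors by $v(0,\cdot)$ changes $\err(W)$ negligibly.
\end{lemma}

\begin{proof}
The sum over the group kills the terms of degrees $1,\dots,q-1$ in $p$. By Cauchy's estimates, the remainder is $|t|^{-q}$ times a small quantity.
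\end{proof}

\section{Proof of Proposition \ref{PropMain}}\label{SecProp}

Our network will be an interpreter. A point near a site carries two pieces of information: the site is a position in a program, and the local coordinate is the datum on which the program acts. The program will simulate the network itself. Each of the two cancels the errors of the other.

\subsection{Tables and flowcharts}
Let $\Lambda$ be a finite set of \emph{digits} on which the powers of $\zeta$ act freely, except for one fixed digit $0$. We choose a representative $j_0$ in each free orbit, and call $a$ the \emph{index} of $\zeta^aj_0$. The set $\Lambda$ will be built by adding new orbits as we need them. A \emph{placement} is an injective map $p:\Lambda\to\C$ with $p_{\zeta j}=\zeta p_j$. All placements will lie in a fixed compact neighbourhood of one of them. The digit $j$ has a site $t^6p_j\e_1$ and a \emph{strip}
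$$U_j=\{|x-t^6p_j|<|t|^2,\ |z_i|<|t|^{21}\text{ for }i\ge2\}.$$
A \emph{table} has one or two inputs and one or two outputs, numbered from $0$, and acts on strips. We use the following ones.
\begin{itemize}
\item The \emph{shear table} acts on each $U_j$ by $Z_{t^6p_j}$.
\item The \emph{jump} of a partially defined injection $\theta$ of $\Lambda$ translates $U_j$ onto $U_{\theta(j)}$. We use $\rho^{\pm1}$, $\sigma^{\pm1}$ and $\tau^{\pm1}$, where $\rho(j)=\zeta j$, and $\sigma,\tau$ are defined below.
\item The \emph{test} of a \emph{bit} $b:\Lambda\to\{0,1\}$ sends $U_j$ by the identity to the output $b(j)$. The \emph{merge} of $b$ accepts $U_j$ at the input $b(j)$ and sends it by the identity to its single output.
\item The \emph{fork} sends each $U_j$ by the identity to both of its outputs.
\end{itemize}
All these maps commute with translations in $y$. An \emph{instruction} is a letter or a table. Each digit will have a \emph{role}: \emph{zero} for the digit $0$, and otherwise either \emph{halt} or a pair $(a,o)$, where $a$ is an instruction and $o\in\{0,1\}$. We use one bit to tell whether $j=0$, a set of bits coding the index, and a set of $n$ bits coding the role. This is possible for large $n$, since the number of roles is an affine function of $n$. The list of instructions and these codes are fixed before $\Lambda$.

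A \emph{flowchart} is a finite directed graph whose nodes are labelled by instructions, with at most one arrow at each input and at each output. A node labelled by a table is a \emph{call}. To \emph{protect} a call is to replace it by the balanced word of Lemma \ref{LemLocal}. For a test or the fork, each output $o$ gives a letter $b$ as in that lemma, and a null word $W_o$ beginning with it. We then use the two words $W_o^{q+o}$ and identify their first calls. For a merge we proceed symmetrically and identify the last calls. The other calls in these words use only one input and one output.

We give \emph{addresses} to the nodes of a group as follows. A group of $m\in\{q,q+1\}$ nodes receives the digits $\omega j_0$ with $\omega^m=1$, where $j_0$ represents a new orbit. Two groups which share a call use the same $j_0$, and the shared call receives $j_0$. As $q$ and $q+1$ are coprime, distinct nodes have distinct addresses. All addresses have even index, and each group is placed on a regular polygon centred at $0$.

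\subsection{The network}
Let $\pi$ exchange $x$ and $y$. The \emph{interpreter} is the following flowchart, in which linear maps are written as words.
\begin{itemize}
\item[a)] An arrow called $\fetch$ enters a tree of tests, which reads the role of the digit.
\item[b)] Each instruction $a$ has a \emph{routine}, whose input $o$ is linked to the leaf $(a,o)$ of this tree. The routine of a letter is its local word. The routine of a table applies successively the local word of $\pi$, the linear map $t^7\pi$, a call of the table, which we call \emph{raw}, the map $t^{-7}\pi$, and the local word of $\pi$. The first two steps are repeated at each input, and the last two at each output. An input $1$ is preceded by the jump $\rho^{-1}$, and an output $1$ is followed by the jump $\rho$.
\item[c)] The output $o$ of the routine of $a$ is linked to the leaf $(a,o)$ of a tree of merges, which uses the bits of the role. Its root is followed by the jump $\tau$, and then by $\fetch$.
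\item[d)] An arrow $\vin$ enters a call of the fork. Its output $1$ leads to a point $\vout$. Its output $0$ leads, through the homothety of ratio $(st)^{-22}$, to the leaf \emph{zero} of the tree of merges.
\item[e)] The leaf \emph{zero} of the tree of tests leads, through $x\mapsto(st)^{22}x$, to $\vout$.
\end{itemize}
In the local coordinate $w$, and whatever the position of the site, the routine of $a$ acts by $a^\flat$, where $a^\flat=a$ for a letter and $a^\flat(w)=t^{-7}a(t^7w)$ for a table.

We protect all the calls except the raw ones, and give addresses to the resulting groups of calls. The raw calls and the two arrows leading to $\vout$ also receive addresses, in new orbits. Let $c_1,\dots,c_m$ be all these \emph{return addresses}. We set $c_0=0$ and $\sigma(c_i)=c_{i+1}$ for $0\le i<m$.

The network $\Net(s,t,p)$ is defined as follows. It has a \emph{private} vertex, with domain $B(|t|^{15})$, for each arrow and each unused output of the protected interpreter. Each node labelled by a letter gives an edge between private vertices. Each table occurs only once, with one vertex for each input and each output, and with edges given by its action on the strips. The domains of an input are the strips it accepts.

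A call with address $c$ gives a \emph{push} edge $z\mapsto z+t^{19}p_c\e_2$ from each private vertex preceding it to the corresponding input of the table. It also gives a \emph{pop} edge $z\mapsto z-t^{19}p_c\e_2$, with domain $t^{19}p_c\e_2+B(|t|^{15})$, from each output of the table to the private vertex which follows. Finally, $\vout$ is a vertex with domain $\{|x|<4,\ |z_i|<|t|^{22}\text{ for }i\ge2\}$, reached by two push edges.

Strips and their images are separated by $x$. Images of pushes and domains of pops are separated by $y$. A private vertex has at most one incoming edge. So this is a network. A vertex other than $\vout$ is \emph{terminal} if no edge starts from it.

We now consider a $|t|^{-q}$-perturbation of $\Net(s,t,p)$ and describe one turn of the interpreter.

\begin{lemma}\label{LemTurn}
There are maps $h_j(w)=t^6p_j\e_1+w+\text{\rm small}$, for $j\in\Lambda$, and a small field $V(p,w)$ for each instruction $a$, input $o$ and output $o'$, with the following properties.

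The field $V$ is holomorphic for $|p|\le|t|$ and for $w,a(w)\in B(R|t|)$ if $a$ is a letter, or for $t^7w$ within $R|t|$ of a site sent from $o$ to $o'$ if $a$ is a table.

Suppose that $j$ and $\zeta j$ have roles $(a,0)$ and $(a,1)$, and that $j'=\tau(\zeta^{o'}j)$ is defined. Let $w$ be as above with $R$ in place of $R|t|$. Then the trajectory from $h_{\zeta^oj}(w)$ at $\fetch$ through the output $o'$ returns to $\fetch$ at $h_{j'}(w')$, where
$$w'=a^\flat\big(w+V(p_j,w)\big)+\text{\rm negligible}.$$
\end{lemma}

\begin{proof}
Along the unperturbed trajectory, the points at private vertices are $O(|t|^{13})$, and at each call $x$ is at bounded distance from the relevant site. So the trajectory stays well inside the domains and \eqref{first} applies. We sort the error terms into three classes.

The first class comes from the table edges in protected calls. A call with address $c$ contributes the error of a table edge, evaluated after a translation by $t^{19}p_c\e_2$. This is holomorphic and small for $|p_c|\le|t|$, so that $p_c$ may be replaced by $0$ by Lemma \ref{LemPoly}. By Lemma \ref{LemLocal}, these terms merely move the site of each digit $i$ by some small $\delta_i\e_1$.

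The second class comes from the letter, push and pop edges of the protected jump $\tau$ which are crossed near the site of $j'$. The third class contains all other terms, including that of the raw call. Each term in these two classes is the pull-back of a fixed small field by an unperturbed prefix. Since the values of local words do not depend on the site, this prefix is given by a formula involving only $w$ and $p=p_{j'}$ in the second class, and only $w$ and $p=p_j$ in the third. For $|p|\le|t|$ and $w$ in the larger set of the statement, the formula is holomorphic and satisfies the bounds required in \eqref{first}. Its values are $O(|t|^{14})$, up to the translation by the return address, and stay in the domain of the edge.

The second class thus sums to $(a^\flat)^*V'(p_{j'},\cdot)$, where $V'$ does not depend on the instruction, and the third to a field $V''(p_j,\cdot)$. Both $V'$ and $V''$ are holomorphic and small for $|p|\le |t|$. We set
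$$h_j(w)=(t^6p_j+\delta_j)\e_1+w+V'(p_j,w),\qquad V(p,w)=V''(p,w)+V'(\zeta^op,w).\qedhere$$
\end{proof}

\subsection{The program}
Let us first see what can be done with the fixed maps $a^\flat\circ(\id+V(0,\cdot))$. We say that an operation is \emph{available} if a flowchart of such maps, independent of the perturbation, performs it up to a negligible error.

By Lemma \ref{LemGlobal}, the letters with parameters $(\tilde s,\tilde t)$ are available between bounded sets, in the coordinate $\hat w=\chi^{-1}(w)$. So are diagonal maps whose entries are Laurent monomials in $\tilde s,\tilde t$ of degree at most $C$: apply first the contractions, then the expansions. Let $\lambda=O(1)$ be such a monomial. Conjugating $M$ by $\lambda\,\id$ multiplies $\nu$ by $\lambda$. Conjugating $E_{21}$ by $x\mapsto\lambda x$ gives $y\mapsto y+\lambda x$, whose commutator with the unit translation in $x$ gives $y\mapsto y\pm\lambda$. These operations keep the points bounded.

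Consequently, in the coordinate $z=\tilde t^{\,7}\hat w$, all the letters with $\nu=\tilde t^{-73}$ are available between sets of size $O(|t|^7)$. In this coordinate the table instructions are small perturbations of the tables with sites $\tilde t^{\,6}p_j\e_1$. We protect their calls. By Lemma \ref{LemLocal}, the tables are then available at bounded distance from some sites $\tilde t^{\,6}\hat p_j\e_1$, with $\hat p-p$ small. As $\hat p$ need not be equivariant, we set
$$s'=\tilde t,\qquad t'=\tilde s\tilde t,\qquad p'_0=0,\qquad p'_{\zeta^aj_0}=\zeta^a\hat p_{j_0}.$$
The piecewise translation from $\tilde t^{\,6}p'_j\e_1$ to $\tilde t^{\,6}\hat p_j\e_1$ is available. Indeed, a tree of tests finds whether $j=0$ and the index $a$ of $j$. If $j\neq0$, we apply $\zeta^{-a}\id$, then $a$ times the jump $\rho$, then the local homothety of ratio $\zeta^a$. If $j=0$, we apply the local homothety of ratio $1/2$, then $2\,\id$. A tree of merges reunites the branches. The inverse is obtained by reversing these steps. By conjugation, all tables and all local words are available at bounded distance from the sites $\tilde t^{\,6}p'_j\e_1$.

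We now write a flowchart, the \emph{program}, which simulates $\Net(s',t',p')$. It has an arrow $[v]$ for each vertex $v$, and the point $z'$ at $v$ is represented by $\hat w=z'/t'^{22}$ on this arrow. By \eqref{st}, both $\tilde t^{\,6}t'^{-4}$ and $\tilde t^{\,66}t'^{-44}$ are bounded.
\begin{itemize}
\item \emph{Letter edges.} Constant linear letters are unchanged, $D_{s'}=D_{\tilde t}$ and $D_{t'}=D_{\tilde s}D_{\tilde t}$. The letter $T$ becomes the translation by $t'^{-22}\e_2$, and $M$ becomes $\hat w\mapsto \hat w/(1+t'^{-44}\hat w_2)$. These maps and their inverses are available.
\item \emph{Table edges.} We rescale so that $z=(\tilde t^{\,6}t'^{-6}z'_1,\,t'^{-22}z'_2,\dots,t'^{-22}z'_k)$. Each strip is then at bounded distance from a site $\tilde t^{\,6}p'_j\e_1$. We apply the same table and undo the rescaling. For the shear table, the rescaling multiplies the coefficient of the shear by $\lambda=\tilde t^{-6}t'^{-16}$, so we conjugate it by the local map $x\mapsto\lambda x$. One flowchart treats all the strips of a table.
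\item \emph{Push and pop edges.} We rescale so that $z=\tilde t^{\,6}t'^{-19}\pi(z')$. The domain $B(|t'|^{15})$ becomes bounded, and the push with address $c_i$ becomes the jump $\sigma^i$ from the digit $0$. The pushes ending at a given vertex are treated together, by stages numbered from $m$ down to $1$. Stage $i$ is a merge of the bit ``$j=0$'' followed by $\sigma$. The input for $j\ne0$ receives the preceding stage, and the other input receives the push with address $c_i$, if there is one. We then undo the rescaling. The pops starting at a given vertex are treated by the reverse flowchart, with $\sigma^{-1}$ and tests.
\end{itemize}

Once all these operations are expanded into instructions, every node of the program belongs to a group. The program depends on the protected interpreter and on the number $m$, but neither on the size of $\Lambda$ nor on the contents of the tables. We may therefore complete the definition of the tables without circularity.

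We give addresses in new orbits to all the nodes of the program. If a node labelled $a$ has address $j$, the digits $j$ and $\zeta j$ receive the roles $(a,0)$ and $(a,1)$. For an arrow from the output $o$ of the node $j$ to the input $o'$ of the node $j'$, we set $\tau(\zeta^oj)=\zeta^{o'}j'$. In this definition, the arrow $[\vin]$ starts at the digit $0$ and the arrow $[\vout]$ ends at the digit $0$. Unused outputs, and the arrows $[v]$ with $v$ terminal, lead to distinct new digits. All remaining digits, including these, have the role \emph{halt}. The map $\tau$ is injective, and $\Net(s,t,p)$ is now completely defined.

\subsection{Renormalization}
Let $j_v$ be the digit at which $[v]$ ends, and set $\iota_v(z)=h_{j_v}(\chi(z/t'^{22}))$. This is a point at the vertex $\fetch$.

\begin{lemma}\label{LemRen}
Let $q$, and then $|t|$, be large enough. To each $|t|^{-q}$-perturbation of $\Net(s,t,p)$ corresponds a $|t'|^{-q}$-perturbation $(\tilde g'_e)$ of $\Net(s',t',p')$. The numbers $s'/t-1$, $t'/(st)-1$ and $p'_j-p_j$ have modulus at most $1/|t|$, and the following holds, along paths which do not depend on the perturbation.
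\begin{itemize}
\item[1)] Each edge $e$ from $v$ to $v'$ is simulated by a non-trivial path which sends $\iota_v(z)$ to $\iota_{v'}(\tilde g'_e(z))$, for all $z\in U'_e$.
\item[2)] One path sends $z\in B(4)$ at $\vin$ to $\iota_{\vin}(I(z))$, with $|I(z)-z|\le1/|t|$. Another one sends it to a point $F(z)$ at $\vout$.
\item[3)] For $z$ in the domain of $\vout$ in $\Net(s',t',p')$, a path sends $\iota_{\vout}(z)$ to a point $X(z)$ at $\vout$.
\item[4)] The first coordinates of $F(z)$ and $X(z)$ are within $1/|t|$ of $x$. The other ones are $O(|t|^{19})$.
\item[5)] Let a trajectory start from $B(4)$ at $\vin$, or from $\iota_v(z)$ with $z$ in a domain of $v$. Until it has completed one of the above paths which apply to its starting point, it is safe and does not reach $\vout$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{LemTurn}, successive turns of the interpreter execute the program, the node $j$ having the error $V(p_j,\cdot)$. The sequence of nodes which simulates an edge is a union of groups. Its prefixes satisfy the bounds of \eqref{first} with an exponent independent of $q$, since the rescalings and the substitutions of Lemmas \ref{LemGlobal} and \ref{LemLocal} are nested a fixed number of times. By Lemma \ref{LemPoly}, each $V(p_j,\cdot)$ may be replaced by $V(0,\cdot)$. Hence the map $\tilde g'_e$ defined by 1) differs from the edge of $\Net(s',t',p')$ by $O(|t|^{C-2q})$. As $|t'|\le2|t|^{7/4}$, this is less than $|t'|^{-q}$ when $q>4C$ and $|t|$ is large.

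Assertions 2), 3) and 4) follow from parts d) and e) of the interpreter and from \eqref{first}, because $t'/(st)-1$ is small and a small quantity remains small after multiplication by $t'^{22}$.

Finally, trajectories branch only at the fork. In the protected call of d), an unused output leads to a terminal vertex. In the raw call, an output which is not used by the program completes the turn at a digit of role \emph{halt}, and the tree of tests then leads to a terminal vertex. The same happens from $\iota_v(z)$ when $v$ is terminal. This gives 5).
\end{proof}

We can now conclude. Take $t_0$ very large, $s_0=t_0^{2/3}$ and $\varepsilon=|t_0|^{-q}$. Condition \eqref{st} is inherited by $(s',t')$, and $|t'|\ge|t|^{3/2}/2$. The placements therefore stay in the prescribed neighbourhood, and Lemma \ref{LemRen} can be applied indefinitely to any $\varepsilon$-perturbation $\Net_0$. We obtain perturbed networks $\Net_n$, with parameters $t_n$ and maps $I_n,F_n,X_n$. We may assume that $r_n:=\sum_{i\ge n}2/|t_i|$ is less than $1/100$.

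We claim that every trajectory of $\Net_n$ from $z\in B(4-r_n)$ at $\vin$ is safe, and that its first coordinate has changed by at most $r_n$ if it reaches $\vout$. We argue by induction on its length, for all $n$ at once. Lemma \ref{LemRen} gives the claim unless the trajectory passes through $\iota_{\vin}(I_n(z))$. In that case it goes on by simulating a strictly shorter trajectory of $\Net_{n+1}$, which starts in $B(4-r_{n+1})$. The latter is safe by induction, so that Lemma \ref{LemRen} applies after each simulated edge. The vertex $\vout$ can then only be reached through $X_n$, and the first coordinate has changed by at most $1/|t_n|+r_{n+1}+1/|t_n|=r_n$. This proves the claim and assertion 1) of Proposition \ref{PropMain}.

Let $\beta_0$ be the path which gives $F$. Let $\beta_{n+1}$ consist of the path which gives $I$, the simulation of $\beta_n$, and the path which gives $X$. The composition along $\beta_n$ is
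$$G_n\circ F_n\circ I_{n-1}\circ\dots\circ I_0,\qquad G_n:=X_0\circ\dots\circ X_{n-1},$$
and assertion 2) follows from the claim. The maps $G_n$ are holomorphic and uniformly bounded on $\{|x|<7/2,\ |z_i|<|t_n|^{22}\text{ for }i\geq2\}$. Let $\varphi_n$ be the first coordinate of $F_n\circ I_{n-1}\circ\dots\circ I_0$. Its other coordinates are $O(|t_n|^{19})$. By Schwarz's lemma, the composition along $\beta_n$ is $G_n(\varphi_n,0,\dots,0)+O(|t_n|^{-3})$. We obtain assertion 3) by extracting limits $\varphi$ of $\varphi_n$ and $\kappa$ of $G_n(\cdot,0,\dots,0)$.\qed

\section{Proof of Theorem \ref{ThmMain}}\label{SecThm}

We first realize prescribed maps as inverse branches of an endomorphism, while keeping control of all the other branches. A finite family of compact sets is \emph{separated} if it has one member, or if it splits into at least two separated subfamilies which some linear form sends into pairwise disjoint closed discs.

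\begin{proposition}\label{PropReal}
Let $(K_i)$ be a separated family of images of closed polydiscs by affine automorphisms of $\C^k$. Let $(g_e)$ be finitely many projective transformations, each without poles on some $K_{i(e)}$, such that $x$ sends the sets $g_e(K_{i(e)})$ into pairwise disjoint closed discs not containing $0$. Let $B_0$ be an open ball centred at $0$.

There exist endomorphisms of $\P$, of arbitrarily large degree and without critical values in $\bigcup K_i$, such that for each $e$ one inverse branch on $K_{i(e)}$ is arbitrarily close to $g_e$, and all the other inverse branches on the $K_i$ take their values in $B_0$.
\end{proposition}

A \emph{shear} is a map $z\mapsto z+Q(\ell(z))v$, where $Q$ is a polynomial and $\ell$ is a linear form with $\ell(v)=0$. We write $[v]$ for the point at infinity in the direction of $v$.

\begin{lemma}\label{LemShear}
Let $A_i$ be affine maps of determinant $1$. If $(Y_i)$ and $(A_i(Y_i))$ are separated families, there are compositions of shears which approximate $A_i$ uniformly near $Y_i$, for all $i$ at once.
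\end{lemma}

\begin{proof}
If $\ell$ sends some subfamilies into disjoint discs and $\ell(v)=0$, Runge's theorem approximates by a shear any map equal to $z+(\alpha\ell(z)+\beta)v$ near each of them, with $\alpha,\beta$ depending on the subfamily. Call this a move. The inverse of a move is a move.

Two moves, the second in a generic direction, translate the subfamilies arbitrarily far apart for each form in a given finite list. Any given sequence of moves can then be performed on one subfamily, leaving the others fixed. By induction, we can translate the $Y_i$ arbitrarily far apart for every coordinate. We can then apply to each of them any product of elementary matrices, hence the linear part of $A_i$. We spread the sets $A_i(Y_i)$ in the same way. It remains to join by translations two configurations in which $y$ separates all the members. We translate along $\e_1$ until $x$ separates them, adjust the coordinates other than $x$, and finally adjust $x$.
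\end{proof}

\begin{lemma}\label{LemReg}
Let $\Psi$ be a composition of shears, $K$ a closed ball and $V$ a neighbourhood of $[\e_1]$ in $\P$. There is an endomorphism of $\P$ without critical values in $K$, with one inverse branch on $K$ arbitrarily close to $\Psi$, and all the others with values in $V\cap\C^k$.
\end{lemma}

\begin{proof}
Assume first that $\Psi(z)=z+Q(y)\e_1$, with $\deg Q=n\geq2$. Let $\Gamma$ be a generic linear conjugate of $(z_i^{n+2})_i$. The zeros of $\id+\Gamma$ are simple, and all of them except $0$ satisfy $x\ne0$. With $A_r=\operatorname{diag}(r^{n+1},r,\dots,r)$, the polynomial map $F_r=\Psi^{-1}+A_r\Gamma A_r^{-1}$ extends to an endomorphism of $\P$. As $r\to\infty$, it tends to $\Psi^{-1}$ on compact sets, while $A_r^{-1}F_rA_r$ tends to $\id+\Gamma$ and $A_r^{-1}K$ shrinks to $0$. The preimages of a point of $K$ are therefore simple and of the form $A_r(a+o(1))$, one for each zero $a$ of $\id+\Gamma$. The zero $a=0$ gives a branch close to $\Psi$, and the other branches tend to $[\e_1]$.

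In general, let $\Psi=\psi_m\circ\dots\circ\psi_1$, where $\psi_i$ has form $\ell_i$ and direction $v_i$. After perturbing the $\psi_i$ and inserting quadratic shears close to the identity, we may assume that all degrees are at least $2$, that $\ell_{i+1}(v_i)\ne0$ and that $v_m=\e_1$. Then $\psi_{i+1}(z)\to[v_{i+1}]$ as $z\to[v_i]$. Choose open neighbourhoods $V_i$ of $[v_i]$ with $\psi_{i+1}(V_i\cap\C^k)\subset V_{i+1}$ and $V_m\subset V$. We apply the first case to $(\psi_1,V_1),\dots,(\psi_m,V_m)$ in this order, each time on a ball containing all the images of $K$ obtained so far, and compose the resulting endomorphisms.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropReal}]
Take $n$ larger than the number of maps $g_e$, and $F_0(z)=(z_i+z_i^n/r^{n-1})_i$ with $r$ large. On a fixed ball containing the $K_i$, the $n^k$ inverse branches of $F_0$ are within $O(1/r)$ of affine maps $B_a$. Their linear parts are invertible and independent of $r$, and their translation parts are $r$ times distinct fixed vectors. The family of all the sets $B_a(K_i)$ is thus separated.

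To each $g_e$ we assign its own copy $B_a(K_{i(e)})$. To each remaining copy we assign an affine map $g$ which sends $K_i$ into $B_0$, in such a way that all the images still lie over disjoint closed discs of the $x$-line not containing $0$. The projective involution
$$\Theta(z)=(1/x,\,z_2/x,\dots,z_k/x)$$
exchanges $0$ and $[\e_1]$. Choose an open neighbourhood $V$ of $[\e_1]$ with $\Theta(V)\subset B_0$. Let $Y_l$ be the copies, and $h_l=\Theta\circ g\circ B_a^{-1}$ the corresponding maps. The sets $h_l(Y_l)$ are separated by $x$.

After a slight change of $g$, no $h_l$ is affine. Sending its polar hyperplane to $\{x=0\}$, we write $h_l=A'_l\circ\Theta\circ A_l$ with $A_l,A'_l$ affine. The conjugate by $\Theta$ of $\operatorname{diag}(b,a,1,\dots,1)$ is a linear map of determinant $ab^{-k}$. Since $ab$ and $ab^{-k}$ can be prescribed, we may assume that $\det A_l=\det A_l'=1$. The conjugate by $\Theta$ of the translation by $c\e_2$ is $y\mapsto y+cx$, so we may also add any $c_l\e_2$ to $A_l$. As $x(A_l(Y_l))$ is a closed disc not containing $0$, a rapidly increasing sequence $(c_l)$ ensures that $y$ separates the sets $A_l(Y_l)$, and also separates the sets $\Theta A_l(Y_l)$ together with $\overline{B_0}$.

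By Lemma \ref{LemShear}, there is a composition of shears $\Psi_1$ close to $A_l$ near $Y_l$. There is another one, $\Psi_2$, close to $A_l'$ near $\Theta A_l(Y_l)$, and close on $\overline{B_0}$ to a large translation along $\e_1$ which sends it into $V$. Let $F_1,F_2$ be given by Lemma \ref{LemReg} for $\Psi_1,\Psi_2$, and set
$$f=F_0\circ F_1\circ\Theta\circ F_2\circ\Theta .$$
The inverse branches of $f$ which use the distinguished branches of both $F_1$ and $F_2$ are close to the maps $g$. Any other branch of $F_1$ lands in $V$, which $\Theta$ sends into $B_0$, and all the branches of $F_2$ send $B_0$ into $V$. Any other branch of $F_2$ lands in $V$ as well. In both cases the last map $\Theta$ leads into $B_0$.
\end{proof}

\emph{The open set $\U$.} We add to the network of Proposition \ref{PropMain} a vertex $*$ with domain $\Omega=B(1)$ and a vertex $*'$ with domain $B(\eta)$, where $\eta$ is very small. We add the edges
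$$*\to\vin:\ z\mapsto z,\qquad *\to*':\ z\mapsto\eta z/100,\qquad *'\to\vin:\ z\mapsto(x/\eta,\,y+2,\,z_3,\dots,z_k),$$
and the following loops at $*$:
$$b_i(z)=(x/4+a_i,\ c_i+\eta_0y,\ \eta_0z_3,\dots,\eta_0z_k).$$
Here the $a_i$ form a finite $1/100$-dense subset of the disc $\{|a|\le1/2\}$, and the $c_i$ are distinct with $0<|c_i|<1/200$. The number $\eta_0<1/500$ is so small that $y$ sends the images of the $b_i$ and a small closed ball $\overline{B_0}\subset\Omega$ centred at $0$ into disjoint discs.

We place all the vertices in one copy of $\C^k$ by affine charts. In each chart the form which separates the incoming images becomes $x$. The origin of $*$ goes to $0$, and the other vertices are placed far apart along $\e_1$. Let $K$ be the union of the closed domains. Decreasing $\varepsilon$, we assume that $\varepsilon<10^{-3}$ and that it is much smaller than the gaps between the images of the edges and $B_0$.

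Consider the endomorphisms which have no critical value in $K$, and whose inverse branches on the closed domains consist of one branch for each edge and of maps into $B_0$. We require that, in the charts, the branch of $e$ be at distance less than $\varepsilon$ from $g_e$, with two exceptions: the bound is $\varepsilon\eta$ for $*\to*'$, and $3/10$ for $*'\to\vin$. These conditions are open, and the branch of each edge depends holomorphically on the endomorphism.

Apply Proposition \ref{PropReal}, with a precision much better than $\varepsilon\eta$, to slightly enlarged domains, that of $*'$ being doubled. We obtain a map $f_0$ of arbitrarily large degree $d$. For $|\lambda|\le1/4$, let $f_\lambda$ be $f_0$ followed by the translation which reads $z\mapsto z+\lambda\eta\e_1$ in the chart of $*'$. Up to the precision chosen, this subtracts $\lambda\e_1$ from the branch of $*'\to\vin$, changes that of $*\to*'$ by $O(\eta^2)$, and changes those of the other edges by $O(\eta)$. If $\eta$ is small enough, all the $f_\lambda$ satisfy the above conditions. We let $\U\subset\Hd$ be the connected component containing them of the open set defined by these conditions.

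\medskip
\emph{Stability.} Let $f\in\U$. Trajectories from $\Omega$ reach $\vin$ inside $B(3)$, and $B_0\subset\Omega$. By Proposition \ref{PropMain}, the whole backward orbit of $\Omega$ lies in $K$. Let $m$ be a smooth probability measure with compact support in $\Omega$. It is classical that $d^{-kn}(f^n)^*m\to\mu_f$ (see \cite{DS}). Hence $J_f\subset K$ and
$$L(f)=\lim_n\int d^{-kn}\sum_{f^n(z')=z}\log|\det Df(z')|\;dm(z).$$
Locally in $\U$, the points $z'$ depend holomorphically on $f$. They lie in the compact set $K\cap f^{-1}(K)$, which contains no critical point. So $L$ is a limit of locally uniformly bounded pluriharmonic functions, and $\U$ is stable.

\medskip
\emph{Absence of hyperbolicity.} The branches of the loops, still denoted by $b_i$, send $\Omega$ into a compact subset of itself. For each sequence $\mathbf i=(i_n)$, the sets $b_{i_1}\circ\dots\circ b_{i_n}(\Omega)$ thus shrink to a point $z_{\mathbf i}(f)$, which is holomorphic in $f$. Its first coordinate is within $2\varepsilon$ of $\sum4^{1-n}a_{i_n}$. Every point of $K$ has a preimage in $B_0$, so $J_f$ meets $\Omega$. As $J_f$ is closed and backward invariant, it contains all the $z_{\mathbf i}(f)$. Let $\xi_{\mathbf i}(f)\in J_f$ be the image of $z_{\mathbf i}(f)$ by the branch of $*\to\vin$.

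The compositions along the paths $\beta_n$ are inverse branches of arbitrarily high iterates of $f$. By Proposition \ref{PropMain} and Cauchy's estimates, their derivatives at $\xi_{\mathbf i}(f)$ have norm at least $1/2$ in the charts. Hence $f$ is not hyperbolic.

\medskip
\emph{Absence of structural stability.} By Montel's theorem, a subsequence of the compositions along the $\beta_n$ converges on $\U\times B(3)$ to a holomorphic map $(f,z)\mapsto\Phi_f(z)$. Let $\xi(f)\in J_f$ be the image of the fixed point of $b_1$ along $*\to*'\to\vin$. Its first coordinate has modulus less than $1/3$.

Fix $f\in\U$ and write $\Phi_f=\kappa\circ\varphi$. By Rouch\'e's theorem, the preimage of $\{\varphi=\varphi(\xi(f))\}$ by the branch of $*\to\vin$ is a graph $x=h(z_2,\dots,z_k)$ over the unit polydisc, with $|h|<1/2$. For any such graph, choose $a_i$ within $1/100$ of $h(0)$. By Schwarz's lemma, $|h-a_i|\le2/100$ over the image of $b_i$. By Rouch\'e's theorem again, the preimage of the graph by $b_i$ is a graph of the same kind. Repeating this, we find a sequence $\mathbf i$ such that $z_{\mathbf i}(f)$ lies on the first graph. Therefore the equality
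\begin{equation}\label{cross}
\Phi_g(\xi_{\mathbf i}(g))=\Phi_g(\xi(g))
\end{equation}
holds for $g=f$. It does not hold on all of $\U$. Indeed, between $f_{-1/4}$ and $f_{1/4}$, the first coordinate of the left-hand side varies by less than $1/10$, and that of the right-hand side by more than $2/5$. As $\U$ is connected, \eqref{cross} fails for maps $g$ arbitrarily close to $f$.

Suppose that $f$ is structurally stable. The closed domains are disjoint, and the preimages of a point of $K$ are uniformly separated. So, for $g$ close to $f$, the conjugacy $h_g$ carries the branch of each edge for $f$ to the branch of the same edge for $g$. By continuity, it sends $\xi_{\mathbf i}(f)$ and $\xi(f)$ to $\xi_{\mathbf i}(g)$ and $\xi(g)$, and it sends their images by $\Phi_f$ to the corresponding images by $\Phi_g$. Thus \eqref{cross} holds for all $g$ close to $f$, which is a contradiction.\qed

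\begin{thebibliography}{SCHL}
\bibitem[AL]{AL} E.~Anders\'en, L.~Lempert, \emph{On the group of holomorphic automorphisms of $\C^n$}, Invent. Math. 110 (1992).
\bibitem[AB]{AB} M.~Astorg, F.~Bianchi, \emph{Hyperbolicity and bifurcations in holomorphic families of polynomial skew products}, Amer. J. Math. 145 (2023).
\bibitem[BBD]{BBD} F.~Berteloot, F.~Bianchi, C.~Dupont, \emph{Dynamical stability and Lyapunov exponents for holomorphic endomorphisms of $\P$}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
\bibitem[BB]{BeBu} F.~Berteloot, X.~Buff, \emph{On the stability of holomorphic families of endomorphisms of $\P$}, arXiv:2501.07675.
\bibitem[BJX]{BJX} F.~Bianchi, Z.~Ji, J.~Xie, \emph{Equilibrium webs and stability for arbitrary families of endomorphisms of projective spaces}, arXiv:2611.06211.
\bibitem[BR]{BR} F.~Bianchi, K.~Rakhimov, \emph{Strong probabilistic stability in holomorphic families of endomorphisms of $\P(\C)$ and polynomial-like maps}, arXiv:2206.04165.
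\bibitem[BT]{BT} F.~Bianchi, J.~Taflin, \emph{Bifurcations in the elementary Desboves family}, Proc. Amer. Math. Soc. 145 (2017).
\bibitem[BD]{BD} C.~Bonatti, L.~J.~D\'iaz, \emph{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. 143 (1996).
\bibitem[BG]{BG} A.~Bouland, T.~Giurgica-Tiron, \emph{Efficient universal quantum compilation: an inverse-free Solovay--Kitaev algorithm}, arXiv:2112.02040.
\bibitem[Buz]{Buz} G.~Buzzard, \emph{Infinitely many periodic attractors for holomorphic maps of 2 variables}, Ann. of Math. 145 (1997).
\bibitem[DeM]{DeM} L.~DeMarco, \emph{Dynamics of rational maps: Lyapunov exponents, bifurcations, and capacity}, Math. Ann. 326 (2003).
\bibitem[DS]{DS} T.-C.~Dinh, N.~Sibony, \emph{Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings}, Lecture Notes in Math. 1998, Springer, 2010.
\bibitem[Duj]{Duj} R.~Dujardin, \emph{Non-density of stability for holomorphic mappings on $\P$}, J. \'Ec. polytech. Math. 4 (2017).
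\bibitem[DRS]{DRS} B.~Durand, A.~Romashchenko, A.~Shen, \emph{Fixed-point tile sets and their applications}, J. Comput. System Sci. 78 (2012).
\bibitem[G\'ac]{Gac} P.~G\'acs, \emph{Reliable cellular automata with self-organization}, J. Stat. Phys. 103 (2001).
\bibitem[FR]{FR} F.~Forstneri\v c, J.-P.~Rosay, \emph{Approximation of biholomorphic mappings by automorphisms of $\C^n$}, Invent. Math. 112 (1993).
\bibitem[Jon]{Jon} M.~Jonsson, \emph{Holomorphic motions of hyperbolic sets}, Michigan Math. J. 45 (1998).
\bibitem[Lyu]{Lyu} M.~Lyubich, \emph{Some typical properties of the dynamics of rational mappings}, Russian Math. Surveys 38 (1983).
\bibitem[MSS]{MSS} R.~Ma\~n\'e, P.~Sad, D.~Sullivan, \emph{On the dynamics of rational maps}, Ann. Sci. \'Ec. Norm. Sup\'er. 16 (1983).
\bibitem[Moo]{Moo} C.~Moore, \emph{Generalized shifts: unpredictability and undecidability in dynamical systems}, Nonlinearity 4 (1991).
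\bibitem[SCHL]{SCHL} I.~Sardharwalla, T.~Cubitt, A.~Harrow, N.~Linden, \emph{Universal refocusing of systematic quantum noise}, arXiv:1602.07963.
\end{thebibliography}

\end{document}
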